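\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Large deviations for real zeros]{Large Deviations for the Number of Real Zeros of Random Taylor Series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random Taylor series, random polynomials, real zeros, large deviations, central limit theorem}

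\begin{abstract}
Let $N(0,r]$ count the zeros in $(0,r]$ of $\sum_k c_k\xi_kz^k$, where $c_k^2$ varies regularly with index $\gamma-1>-1$ and the $\xi_k$ are i.i.d., centered and in the domain of attraction of the normal law. We prove that $N(0,r]/|\log(1-r)|$ satisfies a full large deviation principle as $r\uparrow1$. The rate function depends on $\gamma$ alone, vanishes only at $\sqrt\gamma/(2\pi)$, and is explicit for $\gamma=1$. We also obtain almost sure convergence, variance asymptotics and a Berry--Esseen bound. The large deviation principle extends to polynomials, which settles a conjecture of Can and Nguyen for i.i.d.\ coefficients.
\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Introduction}
Kac \cite{Kac} showed that $\sum_{k\le n}\xi_kz^k$ has on average $(\frac2\pi+o(1))\log n$ real roots when the $\xi_k$ are independent standard normal variables. Ibragimov and Maslova \cite{IM} extended this to centered laws in the domain of attraction of the normal law. For Taylor series with regularly varying weights and coefficients of finite variance, Flasche and Kabluchko \cite{FK} proved
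\begin{equation}\label{eq:FK}
\E N[0,r]\sim\frac{\sqrt\gamma}{2\pi}\,|\log(1-r)|,\qquad r\uparrow1.
\end{equation}
Nguyen and Vu \cite{NV1} reproved this for independent coefficients with bounded $(2+\eps)$-th moments.

Results beyond the mean mostly concern polynomials and require $2+\eps$ moments. They include variance estimates and central limit theorems \cite{Mas,NV2,DN,Ng} and a strong law of large numbers \cite{Do}. The exponent governing the probability of having no real root is known to be universal \cite{DPSZ}, even assuming only finite variance \cite{GM}.

Less is known about other large deviations. Schehr and Majumdar \cite{SM} conjectured that the Kac polynomial has about $x\log n$ roots in $[0,1]$ with probability $n^{-I(x)+o(1)}$, and Poplavskyi and Schehr \cite{PS} derived a formula for $I$. Related rigorous results were obtained for truncated orthogonal matrices in \cite{GP} and for thinned zeros of the Gaussian power series in \cite{FTZ}. Exponential concentration for zeros of stationary Gaussian processes was proved in \cite{BDFZ}. Can and Nguyen \cite{CN} conjectured that deviations of order $\log n$ in the number of real roots have polynomially small probability. With $2+\eps$ moments they proved this for the lower tail, and they bounded the upper tail by $Ce^{-c\sqrt{\log n}}$.

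We determine the exponent of both tails, over the whole range of deviations, under hypotheses weaker than those of \cite{FK}.

\subsection{Main results}
Throughout, $\xi_0,\xi_1,\ldots$ are i.i.d.\ real random variables such that
\[
\E\xi_0=0,\qquad\P[\xi_0=0]<1,\qquad V(x):=\E[\xi_0^2;|\xi_0|\le x]\text{ varies slowly at }\infty.
\]
The last condition describes the domain of attraction of the normal law, and holds if $\E\xi_0^2<\infty$. The real weights satisfy $c_k^2=k^{\gamma-1}L(k)$ for $k\geq 1$, with $\gamma>0$ and $L$ slowly varying. Put
\[
f(z)=f_\infty(z)=\sum_{k=0}^\infty c_k\xi_kz^k,\qquad f_n(z)=\sum_{k=0}^nc_k\xi_kz^k.
\]
Let $N(A)$ and $N_{f_n}(A)$ be their numbers of zeros in $A$, with multiplicity. (The zero polynomial is assigned the count $0$.) Write $T_r=|\log(1-r)|$ and $\mu=\sqrt\gamma/(2\pi)$.

\begin{theorem}\label{thm:ldp}
There is a continuous convex function $I_\gamma:[0,\infty)\to[0,\infty)$, depending only on $\gamma$ and vanishing only at $\mu$, such that $N(0,r]/T_r$ satisfies the large deviation principle (LDP) with speed $T_r$ and good rate function $I_\gamma$ as $r\uparrow1$. In particular,
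\begin{align*}
\P[N(0,r]\ge xT_r]&=(1-r)^{I_\gamma(x)+o(1)}\qquad(x>\mu),\\
\P[N(0,r]\le xT_r]&=(1-r)^{I_\gamma(x)+o(1)}\qquad(0<x<\mu).
\end{align*}
For every $\theta\in\R$, the limit $\Lambda_\gamma(\theta)=\lim_{r\uparrow1}T_r^{-1}\log\E e^{\theta N(0,r]}$ exists and is finite, and $I_\gamma$ is its Legendre transform. Moreover, $N(0,r]/T_r\to\mu$ almost surely and in every $L^p$, $p<\infty$.
\end{theorem}

The multiplicity of the zero at the origin has a geometric tail. It does not affect the last assertion, which therefore contains \eqref{eq:FK}. It does change the upper tail when $\P[\xi_0=0]>0$, which is why the origin is left out.

\begin{theorem}\label{thm:explicit}
For all $\theta\in\R$,
\[
\Lambda_1(\theta)=\frac1{4\pi}\int_\R\log\bigl(1+(e^{2\theta}-1)\sech\pi y\bigr)\,dy=\frac1{16}-\frac1{\pi^2}\arccos^2\frac{e^\theta}{\sqrt2},
\]
where $\arccos^2u=-\operatorname{arcosh}^2u$ for $u>1$.
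\end{theorem}

This agrees with the prediction of \cite{PS}. For Gaussian coefficients, $c_k=1$ and $\theta<0$, it also follows from \cite{FTZ}.

\begin{theorem}\label{thm:clt}
There is $v_\gamma\in(0,\infty)$, depending only on $\gamma$, such that $\Var N(0,r]\sim v_\gamma T_r$. With $\Phi$ the standard normal distribution function,
\[
\sup_x\left|\P\left[\frac{N(0,r]-\E N(0,r]}{\sqrt{\Var N(0,r]}}\le x\right]-\Phi(x)\right|=O\left(\frac{\log^2T_r}{\sqrt{T_r}}\right).
\]
\end{theorem}

\begin{theorem}\label{thm:poly}
The variables $N_{f_n}(0,1]/\log n$ satisfy the LDP with speed $\log n$ and rate function $I_\gamma$.
\end{theorem}

Theorems \ref{thm:explicit} and \ref{thm:poly} prove the conjecture of \cite{SM} in the sense of an LDP. They also give \cite[Conjecture 1.1]{CN} for i.i.d.\ coefficients.

\begin{corollary}
Let $c_k=1$ and $\eps>0$. There are $c,C>0$ such that, for large $n$,
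\[
n^{-C}\le\P\bigl[|N_{f_n}(\R)-\E N_{f_n}(\R)|\ge\eps\log n\bigr]\le n^{-c}.
\]
\end{corollary}
\begin{proof}
Taking weights $(-1)^k$ or reversing the coefficients, we can apply Theorem \ref{thm:poly} to each of $(0,1]$, $[-1,0)$, $[1,\infty)$ and $(-\infty,-1]$. As $I_1$ is good and $N_{f_n}(\R)\le n$, the mean is $(\frac2\pi+o(1))\log n$. The upper bound follows by a union bound. The lower bound holds because $I_1(\frac2\pi+2\eps)<\infty$.
\end{proof}

We do not treat other stable domains of attraction, or the point probabilities $\P[N(0,r]=k]$.

\medskip\noindent\emph{Notation.} The letters $c,C$ stand for positive constants whose values may vary. They may depend on the law of $\xi_0$ and on the weights.

\section{Method of proof of Theorem \ref{thm:ldp}}
\subsection{The main lemmas}
For $j\ge0$, \emph{window} $j$ is the interval $[\exp(-e^{-j}),\exp(-e^{-j-1}))$. Window $-1$ is $(0,1/e)$. Let $N_j$ be the number of zeros of $f$ in window $j$, and let $S_T=\sum_{j=-1}^{T-1}N_j$. For $r$ close to $1$,
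\begin{equation}\label{eq:sandwich}
S_{T-1}\le N(0,r]\le S_{T+1},\qquad T=\lfloor T_r\rfloor.
\end{equation}

\begin{lemma}\label{lem:exp}
For every $\theta>0$ there is $C_\theta$ such that $\E\exp(\theta\sum_{j\in J}N_j)\le C_\theta^{|J|}$ for all finite sets $J$ of windows.
\end{lemma}

\begin{lemma}\label{lem:approx}
For every large integer $\ell$ there are random variables $\hat S_T^\ell$, and a bounded variable $Z^\ell\ge0$ whose law depends only on $\gamma$ and $\ell$, with the following properties.
\begin{itemize}
\item[(a)] $\P[Z^\ell=0]\ge ce^{-\gamma\ell^2/2}$, and for all $\theta\in\R$,
\[
\lim_{T\to\infty}T^{-1}\log\E e^{\theta\hat S_T^\ell}=\Lambda^\ell(\theta):=\ell^{-2}\log\E e^{\theta Z^\ell}.
\]
\item[(b)] For all $\delta,\lambda>0$, $\ell\ge\ell_0(\delta,\lambda)$ and large $T$, we have $\P[|S_T-\hat S_T^\ell|>\delta T]\le e^{-\lambda T}$.
\end{itemize}
\end{lemma}

Let $Y$ be the centered stationary Gaussian process with covariance $\rho(s)=\sech^\gamma(s/2)$. In the \emph{hyperbolic model}, where the $\xi_k$ are standard normal and $c_k^2=\binom{k+\gamma-1}{k}$, a comparison of covariances gives
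\begin{equation}\label{eq:hyp}
(1-x^2)^{\gamma/2}f(x)=Y(s),\qquad x=\tanh(s/2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ldp} given Lemmas \ref{lem:exp} and \ref{lem:approx}]
By \eqref{eq:sandwich} and Lemma \ref{lem:exp}, it suffices to consider $S_T/T$. By the G\"artner--Ellis theorem, $\hat S_T^\ell/T$ satisfies the LDP with the Legendre transform $I^\ell$ of $\Lambda^\ell$ as rate function. This function has a single zero $\mu_\ell$.

Part (b) says that the $\hat S_T^\ell/T$ are exponentially good approximations of $S_T/T$. By \cite[Theorem 4.2.16(a)]{DZ}, $S_T/T$ then satisfies the weak LDP with rate function
\[
I_\gamma(x)=\sup_{\delta>0}\liminf_{\ell\to\infty}\inf_{|y-x|<\delta}I^\ell(y),
\]
which depends only on $\gamma$. Lemma \ref{lem:exp} gives exponential tightness, so the LDP is full and $I_\gamma$ is good. The argument applies along every subsequence of $\ell$, and rate functions are unique. Hence $\liminf$ may be replaced by $\limsup$, and $I_\gamma$ inherits convexity from the $I^\ell$. Varadhan's lemma, applicable by Lemma \ref{lem:exp}, and convex duality give the assertions about $\Lambda_\gamma$.

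By (b), the zeros of $I_\gamma$ lie within $2\delta$ of $\mu_\ell$ for large $\ell$. So there is exactly one zero. By the Borel--Cantelli lemma and Lemma \ref{lem:exp}, $S_T/T$ converges to it almost surely and in $L^p$. Rice's formula in the hyperbolic model identifies it as $\pi^{-1}\sqrt{-\rho''(0)}=\mu$.

It remains to prove finiteness. Part (a) gives $I_\gamma(0)\le\gamma/2$. The spectral density of $Y$ is proportional to $|\Gamma(\gamma/2+i\omega)|^2>0$. For fixed $x>0$, the covariance matrix of $(Y(k/x))_{k\le n}$ therefore has eigenvalues bounded above and below, uniformly in $n$. So this vector alternates in sign with probability at least $c_x^n$. By \eqref{eq:hyp}, $I_\gamma$ is finite at arbitrarily large points. Being convex and lower semicontinuous, it is finite and continuous on $[0,\infty)$.
\end{proof}

\subsection{Method of proof of Lemmas \ref{lem:exp} and \ref{lem:approx}}
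The usual bounds from Jensen's formula \cite{IM,FK} do not give exponential moments of all orders, because a single large coefficient is too likely. We delete such coefficients with a differential operator, as in Laguerre's proof of Descartes' rule. Many zeros then force the function to be very small. We show that this is unlikely by resampling groups of coefficients, as in Littlewood--Offord theory. The two-constants argument used there goes back to Borwein, Erd\'elyi and K\'os \cite{BEK}.

For Lemma \ref{lem:approx} we split the coefficients into independent groups, as is done in \cite{DPSZ,GM}. One large coefficient can suppress the zeros in $\delta T$ windows with only exponentially small probability, so this effect cannot be discarded. However, it costs about $\gamma$ per window in the exponent, whereas the Gaussian limit avoids zeros at a cost of at most $\gamma/2$. This is the reason for universality.

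\section{Local convergence to the Gaussian process}
\subsection{Blocks and jumps}
Choose an increasing function $b>0$ with $b(x)^2\sim xV(b(x))$. It varies regularly with index $1/2$, and $b(x)\ge c\sqrt x$ for $x\ge1$. With $\varphi$ the characteristic function of $\xi_0$, we have \cite[Ch.~XVII]{Fel}
\begin{gather}
\log\varphi(y)\sim-\tfrac12y^2V(1/|y|)\qquad(y\to0),\label{eq:cf}\\
x\,\E\bigl[(|\xi_0|/b(x))^p;\,|\xi_0|>b(x)\bigr]\to0\qquad(x\to\infty,\ 0\le p<2).\label{eq:tail}
\end{gather}
By \eqref{eq:cf} and Potter's bounds, a \emph{weighted CLT} holds. If the real weights $\omega_{w,k}$, $k\le Cw$, are bounded and $w^{-1}\sum_k\omega_{w,k}^2\to s^2$, then $b(w)^{-1}\sum_k\omega_{w,k}\xi_k$ converges in law to the centered normal law of variance $s^2$.

Define \emph{blocks} $B_0=\{0,1,2\}$ and $B_i=\mathbb Z\cap[e^i,e^{i+1})$ for $i\ge1$. Put $b_i=b(e^i)$ and $\sigma_i=b_i|c_{\lceil e^i\rceil}|$, replacing the finitely many vanishing $\sigma_i$ by $1$. Then $\sigma_{i+1}/\sigma_i\to e^{\gamma/2}$, and $|c_k|b_i\le C\sigma_i$ for $k\in B_i$.

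An index $k\in B_i$ is a \emph{jump} if $|\xi_k|>b_i$. Write $\xi_k=\xi_k^\circ+\xi_k^\bullet$, where $\xi_k^\bullet=\xi_k$ at jumps and $\xi_k^\bullet=0$ elsewhere. Let $\cG$ be the $\sigma$-field generated by all $\xi_k^\bullet$. Let $\nu_i$ be the number of jumps in $B_i$, and set
\[
W_i=\max_l\frac1{\sigma_i}\Bigl|\sum_{k\in B_i,\,k\le l}c_k\xi_k^\circ\Bigr|,\qquad R_i=\sum_{k\in B_i}\frac{|\xi_k^\bullet|}{b_i},\qquad X_i=W_i+\nu_i.
\]
For $1\le p<2$ we have $\E R_i^p\le(\E R_i)^p+\sum_{k\in B_i}\E(|\xi_k^\bullet|/b_i)^p$. So \eqref{eq:tail} gives
\begin{equation}\label{eq:R}
\E\nu_i\to0,\qquad\E R_i^p\to0\qquad(i\to\infty).
\end{equation}
The normalized summands in $W_i$ are bounded, and so are the sums of their variances and of the moduli of their means. Bernstein's and Doob's inequalities thus give $\sup_i\E e^{X_i}<\infty$. Put $X_j^*=\sum_i(1+|i-j|)^{-2}X_i$. Since the $X_i$ are independent and $\E e^{\omega X_i}\le(\E e^{X_i})^\omega$ for $0\le\omega\le1$,
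\begin{equation}\label{eq:X}
\E\exp\Bigl(\frac13\sum_{j\in J}X_j^*\Bigr)\le C^{|J|}\qquad\text{for all finite }J\subset\mathbb N_0.
\end{equation}

\subsection{Functional limit theorem}
Let $U=[1/e,1]$, and let $\|\cdot\|$ be the supremum norm on the disc $|t-1|\le3/4$. For $j\ge0$ put
\[
G_{j,i}(t)=\frac1{\sigma_j}\sum_{k\in B_i}c_k\xi_k\exp(-kte^{-j}),\qquad G_j=\sum_iG_{j,i}.
\]
Then $N_j$ is the number of zeros of $G_j$ in $(1/e,1]$. Superscripts $\circ$ and $\bullet$ indicate that $\xi_k$ is replaced by $\xi_k^\circ$ or $\xi_k^\bullet$. Partial summation gives
\begin{equation}\label{eq:kappa}
\|G_{j,i}^\circ\|\le C\kappa_{i-j}W_i,\quad\|G_{j,i}^\bullet\|\le C\kappa_{i-j}R_i,\qquad
\kappa_h=\begin{cases}e^{0.45\gamma h},&h\le0,\\\exp(-e^h/8),&h>0.\end{cases}
\end{equation}

The next lemma is a blockwise form of the functional limit theorem in \cite{FK}.

\begin{lemma}\label{lem:flt}
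Let $\mathsf B$ be a Brownian motion. As $j\to\infty$, jointly for finitely many pairs $(h,i)$,
\[
G_{j+h,j+i}(t)\Longrightarrow e^{-\gamma h/2}\int_{e^i}^{e^{i+1}}\exp(-ute^{-h})\,u^{(\gamma-1)/2}\,d\mathsf B(u).
\]
The numbers of zeros in $(1/e,1]$ of finite sums of these functions over $i$ converge jointly. Also, $(N_{j+h})_h$ converges to the sequence of numbers of zeros of $Y$ in $[h,h+1)$.
\end{lemma}
\begin{proof}
The weighted CLT gives convergence of finite-dimensional distributions. The functions are entire and, by partial summation, bounded in probability on every disc. This gives tightness. By \eqref{eq:kappa} we may sum over all $i$, and the resulting limit is a constant multiple of $t^{-\gamma/2}Y(h-\log t)$. By Bulinskaya's lemma, the limits almost surely have only simple zeros in $U$, and none at its endpoints. The number of zeros is continuous at such functions.
\end{proof}

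\subsection{Probability of small values}
Fix $C_0$ such that $\sup_U(|g|+|g'|+|g''|)\le C_0\|g\|$ for analytic $g$. An analytic function $G$, real on $U$, is \emph{$\eta$-stable} if $|G|>\eta$ at both endpoints of $U$ and $\max(|G|,|G'|)>C_0\eta$ on $U$. In that case, real perturbations of norm at most $\eta$ do not change the number of zeros in $U$. Indeed, they create neither multiple zeros nor zeros at the endpoints.

\begin{lemma}\label{lem:stable}
For large $j$, $e^{-j/3}\le\eta\le1$ and every deterministic analytic $g$ that is real on $U$,
\[
\P\bigl[G_{j,j}+g\text{ is not $\eta$-stable and }\|G_{j,j}+g\|\le\eta^{-1/2}\bigr]\le C\eta^{1/2}.
\]
\end{lemma}
\begin{proof}
Fix $t\in U$ and $y\in\R^2$ with $1\le|y|\le e^{j/3}$. For at least $ce^j$ indices $k\in B_j$, the coefficient of $\xi_k$ in $y_1G_{j,j}(t)+y_2G_{j,j}'(t)$ has modulus comparable to $|y|/b_j$. By \eqref{eq:cf} and Potter's bounds, the characteristic function of $(G_{j,j}(t),G_{j,j}'(t))$ at $y$ has modulus at most $e^{-c|y|}$.

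Esseen's inequality \cite{Ess} bounds the mass of a ball of radius $\eta$ in $\R^d$ by $C\eta^d$ times the integral of this modulus over $|y|\le1/\eta$. So our vector lies in a given ball of radius $C\eta$ with probability $O(\eta^2)$. Similarly, its first coordinate lies in a given interval of length $2\eta$ with probability $O(\eta)$. Now take a union bound over the endpoints of $U$ and a net of mesh $\eta^{3/2}$.
\end{proof}

\section{Boundedness of exponential moments}
In this section we treat $f_n$ for all $n\le\infty$, and $G_j$, $N_j$ are formed from $f_n$. We use the following consequence of Rolle's theorem. Let $p$ be a real polynomial with only real roots. If a real series $\sum a_ke^{-u_kt}$ has $m$ zeros in an interval, then $p(-\partial)\sum a_ke^{-u_kt}=\sum p(u_k)a_ke^{-u_kt}$ has at least $m-\deg p$ zeros there.

\subsection{Zeros away from $1$}
\begin{lemma}\label{lem:away}
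For $r<1$ and $\lambda>0$ there is $m_0$ such that $\P[N_{f_n}(0,r]\ge m]\le e^{-\lambda m}$ whenever $m_0\le m\le\sqrt n$.
\end{lemma}
\begin{proof}
Fix a small $\eps>0$. Call $k$ typical if $c_k\ne0$ and $\delta\le|\xi_k|\le1/\delta$. Choose $A$ large and then $\delta$ small. For large $m$, the following hold outside an event of probability $e^{-\lambda m}$:
\begin{itemize}
\item[(i)] the first typical index $K$ is at most $Am$;
\item[(ii)] at most $\eps m$ atypical indices $k\le Am$ have $c_k\xi_k\ne0$;
\item[(iii)] at most $\eps m$ indices have $|\xi_k|>e^{\eps m}(k+1)^2$.
\end{itemize}
Indeed, the failure probabilities are at most $C(\frac{1+\P[\xi_0=0]}2)^{Am}$, $2^{Am+1}\pi_\delta^{\eps m}$ and $(Ce^{-\eps m})^{\eps m}$, where $\pi_\delta\to0$ as $\delta\to0$.

Let $\cS$ consist of the indices in (iii) and the indices $k<K$ with $c_k\xi_k\ne0$. Then $K\notin\cS$ and $s=|\cS|\le2\eps m$. Put $p(k)=\prod_{l\in\cS}(k-l)$. Each value of $|K-l|$ occurs at most twice, so $|p(K+h)/p(K)|\le\binom{h+s}s^2$. The function
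\[
g(x)=\sum_{0\le h\le n-K}\frac{p(K+h)c_{K+h}\xi_{K+h}}{p(K)c_K\xi_K}\,x^h
\]
has $g(0)=1$. Since $\sum_h\binom{h+s}s^2y^h\le(1-\sqrt y)^{-2s-2}$, we have $|g|\le\exp(C_r\eps m+o(m))$ on $|x|=\sqrt r$. Jensen's formula and Rolle's theorem give $N_{f_n}(0,r]\le s+C_r\eps m+o(m)$. This is less than $m$ for small $\eps$.
\end{proof}

\subsection{Probability of many zeros in several windows}
\begin{proposition}\label{prop:crowd}
For $a,\lambda>0$ there are $j_0,m_0$ such that
\[
\P[N_j\ge m_j\text{ for all }j\in J]\le\exp\Bigl(-\lambda\sum_{j\in J}m_j\Bigr)
\]
for all $n\le\infty$, all finite $J\subset[j_0,\infty)$ and all integers $m_j\ge m_0$ with $am_je^j\le n$.
\end{proposition}
\begin{proof}
Dividing by Blaschke factors, we find $\eps\in(0,a/2]$ such that
\begin{equation}\label{eq:blaschke}
\sup_U|G|\le e^{-4\eps m}\|G\|\qquad\text{if $G$ has at least $m$ zeros in }U.
\end{equation}
Put $K_j=\eps m_je^j$, so that $2K_j\le n$. We shall choose a large $q$, and then $j_0$ and $m_0$. Terms $o(m)$ are deterministic and uniform in $j\ge j_0$, but may depend on $\eps$ and $q$.

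\smallskip\noindent\emph{Step 1: Thinning.}
Go through $J$ in increasing order. Keep the first element, and then keep $j$ if $K_j\ge33K_{j'}$, where $j'$ is the last element kept. The elements dropped after $j'$ have total weight $\sum m_j\le33m_{j'}/(e-1)$. Since $\lambda$ is arbitrary, we may assume that $K_j\ge33K_{j'}$ for all $j'<j$ in $J$.

\smallskip\noindent\emph{Step 2: Deleting large coefficients.}
Put $d_j=\lceil m_j^{7/8}\rceil$ and
\[
\cS_j=\bigcup_i\bigl\{k\in B_i:\log(|\xi_k|/b_i)>d_j(1+|i-j|)\bigr\}.
\]
Call $j$ \emph{tame} if $|\cS_j|\le m_j^{1/3}$ and $X_j^*\le m_j^2$.

Consider $k\in B_i$ with $\log(|\xi_k|/b_i)=A$. It contributes to $\sum_{j\in J}m_j^{3/4}|\cS_j|$ at most $\sum_{|h|<A}(A/(1+|h|))^{6/7}\le CA$, and it contributes nothing unless $A>\dist(i,J)$. By independence and \eqref{eq:tail}, for small $c$,
\[
\E\exp\Bigl(c\sum_{j\in J}m_j^{3/4}|\cS_j|\Bigr)\le\exp\Bigl(C\sum_ie^{-\dist(i,J)/2}\Bigr)\le C^{|J|}.
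\]
If $j$ is not tame, then $m_j^{3/4}|\cS_j|+X_j^*\ge m_j^{13/12}$. Using \eqref{eq:X} and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:wild}
\P\Bigl[\sum_{j\text{ not tame}}m_j\ge\frac12\sum_{j\in J}m_j\Bigr]\le C^{|J|}\exp\Bigl(-cm_0^{1/12}\sum_{j\in J}m_j\Bigr).
\end{equation}

Let $j$ be tame, and write $m,d,K$ for $m_j,d_j,K_j$. Define
\[
p_j(u)=u^{3d}\prod_{k\in\cS_j}\frac{u-ke^{-j}}{1+ke^{-j}}.
\]
For $u\ge0$ we have $|p_j(u)|\le u^{3d}(1+u)^d$ and $|p_j'(u)|\le4du^{3d-1}(1+u)^d$. The operator $p_j(-\partial)$ annihilates the terms of $G_j$ indexed by $\cS_j$. Without these terms, the partial sums of $c_k\xi_k$ within $B_i$ are bounded by
\[
C\sigma_iX_ie^{d(1+|i-j|)}\le C\sigma_ie^{2d(1+|i-j|)}.
\]
We apply partial summation to $p_j(-\partial)G_j$. A block $B_i$ with $i<j$ contributes at most $e^{o(m)-d(j-i)}$ in norm. If $i\ge j$ and $u\ge e^{i-j}$, the indices $k\ge ue^j$ in $B_i$ contribute at most $(Cu)^{Cd}e^{-u/4}\le e^{o(m)-u/8}$. Hence $\|p_j(-\partial)G_j\|\le e^{o(m)}$, and the indices $k>32K$ contribute at most $e^{-4\eps m+o(m)}$.

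Since $\deg p_j=o(m)$, Rolle's theorem and \eqref{eq:blaschke} show that a tame $j$ with $N_j\ge m$ satisfies the event
\[
E_j=\Bigl\{|\cS_j|\le m^{1/3},\ \ \sup_{t\in U}\Bigl|\sum_{k\le\min(32K,n)}p_j(ke^{-j})c_k\xi_ke^{-kte^{-j}}\Bigr|\le e^{-3\eps m}\sigma_j\Bigr\}.
\]

\smallskip\noindent\emph{Step 3: Resampling.}
Let $\nu^{(j)}$ be the number of jumps in $[K,2K]$. We claim that
\begin{equation}\label{eq:Ej}
\P\bigl[E_j\bigm|\cG,\ (\xi_k)_{k\notin[K,2K]}\bigr]\le\exp(\nu^{(j)}-c\eps qm),
\end{equation}
with $c$ independent of $q$. Under this conditioning $p_j$ is fixed, and we may assume $|\cS_j|\le m^{1/3}$. Abbreviate $\pi_k=p_j(ke^{-j})$.

Put $w=\lfloor e^j/q\rfloor$ and $k_l=\lceil K\rceil+lH'w$, where the integer $H'$ is chosen below and depends only on $\gamma$. At least $\eps qm/(2H')$ of the \emph{cells} $\{k_l,\ldots,k_l+w-1\}$ lie in $[K,2K]$. Discard those that contain a jump, and the $O(m^{2/3})$ cells within distance $2m^{1/3}w$ of $\cS_j$. For $k$ in a retained cell, we have $3d/k+\sum_{k'\in\cS_j}|k-k'|^{-1}\le1/w$. Therefore
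\begin{equation}\label{eq:pi}
|\pi_{k'}|\le|\pi_k|e^{|k'-k|/w}\quad\text{for all }k',\qquad\text{and}\qquad\bigl|\log|\pi_k|\bigr|=o(m).
\end{equation}
The second assertion holds because each of the at most $m^{1/3}$ factors indexed by $\cS_j$ lies between $c/(qm)$ and $Cm$ in modulus.

Generate the coefficients in each retained cell by drawing two independent copies $\xi',\xi''$ from their conditional law, and choosing one by a fair coin. Set $t_0=2e^j/w\in[2q,4q]$ and
\[
\Delta_l(t)=\sum_{k=k_l}^{k_l+w-1}\pi_kc_k(\xi_k'-\xi_k'')e^{-(k-k_l)te^{-j}},\qquad\Sigma_l=|\pi_{k_l}c_{\lceil K\rceil}|\,b(w).
\]
By \eqref{eq:pi} and regular variation, $|\log(\Sigma_l/\sigma_j)|=o(m)$. Call the cell \emph{active} if $|\Delta_l(t_0)|\ge\Sigma_l/H$ and all partial sums of $\Delta_l(0)$ have modulus at most $H\Sigma_l$.

The weights in $\Delta_l(0)$ and $\Delta_l(t_0)$ are comparable to $|\pi_{k_l}c_{\lceil K\rceil}|$, with constants depending only on $\gamma$. By \eqref{eq:tail}, the probability that a cell has no jump tends to $1$ as $w\to\infty$. The weighted CLT and L\'evy's maximal inequality thus provide $H=H(\gamma)$ such that each retained cell is active with probability at least $1/2$, independently of the others. Choose $H'$ with $H\sum_{h\ge1}e^{-hH'}\le1/(2H)$.

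Fix both copies and the coins of the inactive cells. We show that at most one choice of the remaining coins produces $E_j$. For two distinct choices, the sums in $E_j$ differ by $e^{-k_lte^{-j}}\Psi(t)$, where
\[
\Psi(t)=\sum_{l'}\pm\Delta_{l'}(t)e^{-(k_{l'}-k_l)te^{-j}}.
\]
Here $l'$ runs over the cells where the choices differ, and $l$ is the first of them. We have $|\Delta_{l'}(t_0)|\le H\Sigma_{l'}\le H\Sigma_le^{(l'-l)H'}$, while the exponential factor at $t_0$ equals $e^{-2(l'-l)H'}$. Hence
\[
|\Psi(t_0)|\ge\Sigma_l/(2H)\ge e^{-o(m)}\sigma_j.
\]
On the half-disc $\{\operatorname{Re}t>0,\ |t|<5q\}$, partial summation gives $|\Psi|\le e^{o(m)}\sigma_j$. Slit this half-disc along $U$. The harmonic measure of the slit seen from $t_0$ is bounded below in terms of $q$, so the two-constants theorem gives $\sup_U|\Psi|\ge e^{-o(m)}\sigma_j$. On $U$ we have $e^{-k_lte^{-j}}\ge e^{-2\eps m}$. The two sums thus differ by more than $2e^{-3\eps m}\sigma_j$ somewhere on $U$, and they cannot both satisfy $E_j$.

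The probability in \eqref{eq:Ej} is therefore at most $\E2^{-\#\{\text{active cells}\}}\le(3/4)^{\#\{\text{retained cells}\}}$. This proves the claim.

\smallskip\noindent\emph{Step 4: Conclusion.}
For $j'<j$, the event $E_{j'}$ is determined by $\cG$ and the coefficients of index at most $32K_{j'}<K_j$. The variables $\nu^{(j)}$ are independent, and $\E e^{\nu^{(j)}}\le C$. Iterating \eqref{eq:Ej} gives $\P[\bigcap_{j\in J'}E_j]\le\prod_{j\in J'}Ce^{-c\eps qm_j}$ for $J'\subset J$. Sum over the subsets $J'$ carrying at least half of $\sum_Jm_j$, and add \eqref{eq:wild}. Taking $q$, and then $j_0$ and $m_0$, large completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:exp}}
Apply Proposition \ref{prop:crowd} with $\lambda=2\theta+1$. Insert the bound
\[
e^{2\theta N_j}\le e^{2\theta m_0}+\sum_{m\ge m_0}e^{2\theta m}\mathbf 1_{\{N_j\ge m\}}
\]
in the product over $j\in J\cap[j_0,\infty)$, and expand. The expectation of the product is at most $(e^{2\theta m_0}+1)^{|J|}$. The windows $j<j_0$ are handled by Lemma \ref{lem:away} and the Cauchy--Schwarz inequality. \qed

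\medskip
For fixed $a>0$ and large finite $n$, the same proof applies to $\min(N_j,\log n)$, provided that $ae^j\log n\le n$ for $j\in J$.

\begin{corollary}\label{cor:sparse}
For $\delta\in(0,1)$ and $\lambda>0$ there is $\eps>0$ with the following property. For large $T$, outside an event of probability $e^{-\lambda T}$, every set of at most $\eps T$ windows $j\le T$ contains at most $\delta T$ zeros of $f$. For fixed $a>0$, the same holds for $f_n$ with $T=\log n$, if only windows with $ae^j\log n\le n$ are admitted.
\end{corollary}
\begin{proof}
A union bound gives the failure probability $2^{T+2}C_\theta^{\eps T}e^{-\theta\delta T}$. Choose $\theta$ large and then $\eps$ small.
\end{proof}

\section{Approximation by sums of independent variables}\label{sec:approx}
We return to the series $f$. Fix a large $\ell$, and put
\[
h=\lceil\sqrt\ell\rceil,\qquad M=\lfloor\ell^{1/4}\rfloor,\qquad\eta=e^{-\gamma\ell/5}.
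\]
Divide $\mathbb N_0$ into consecutive \emph{stretches} $Q$ of $\ell^2$ integers. The \emph{core} of $Q$ consists of the $j$ with $[j-\ell,j+h]\cap\mathbb Z\subset Q$. For such $j$ put $\hat G_j=\sum_{i=\min Q}^{j+h}G_{j,i}$. Let $\hat N_j$ be the minimum of $M$ and the number of zeros of $\hat G_j$ in $(1/e,1]$, and let $Z_Q$ be the sum of $\hat N_j$ over the core.

Window $j$ is \emph{quiet} if $\|G_j^\bullet\|\le\eta/4$, and \emph{loud} if $\min_U|G_j^\bullet|\ge1/\eta$. A stretch is \emph{clean} if its windows are quiet and its blocks contain no jumps. These notions are $\cG$-measurable. Define $\hat S_T^\ell$ as the sum of $Z_Q$ over the clean stretches $Q\subset[0,T)$.

\subsection{The effect of the jumps}
\begin{lemma}\label{lem:jumps}
Let $D_T$ be the number of $j\in[0,T)$ lying in no clean stretch, and let $D_T'$ be the number of those that are not loud. Then
\[
\log\E e^{0.6\gamma D_T}=o(T),\qquad\log\E e^{\theta D_T'}=o(T)\quad\text{for every }\theta>0.
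\]
\end{lemma}
\begin{proof}
If $R_i>0$, then $R_i>1$. For $d,A>0$, define the \emph{$(d,A)$-shadow} of such a block to be
\[
\Bigl[i-A-\frac{\log R_i}{10d},\ i+A+\frac{\log R_i}d\Bigr].
\]
Let $\mathcal N$ be the number of $j\in[0,T)$ covered by shadows. Block $i$ contributes a factor at most $CR_i^{1.65}$ to $e^{3d\mathcal N/2}$, and it contributes only if $R_i\ge e^{10d(i-T-A)}$. By independence and \eqref{eq:R}, used with $p=1.65$ for $i\le T+A$ and with $p=1.9$ for larger $i$,
\begin{equation}\label{eq:shadow}
\log\E e^{3d\mathcal N/2}=o(T).
\end{equation}
If $j$ is not covered, then
\begin{equation}\label{eq:uncovered}
R_i\le e^{-dA}e^{d(j-i)}\quad(i\le j),\qquad R_i\le e^{-dA}e^{10d(i-j)}\quad(i>j).
\end{equation}

First take $d=0.4\gamma$. For large $A$, \eqref{eq:kappa} and \eqref{eq:uncovered} show that uncovered windows are quiet. So a window outside all $(d,A+\ell^2)$-shadows lies in a clean stretch. The first assertion follows from \eqref{eq:shadow}.

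Now take an integer $d\ge2\theta$. The uncovered windows in $[0,T)$ form at most $1+\nu$ intervals, where $\nu=\#\{i<T:R_i>0\}$. By \eqref{eq:R}, $\log\E e^{C\nu}=o(T)$ for every $C$. Fix one of these intervals, $[j_1,j_2]$. Its blocks contain no jumps. Let $P$ be the Taylor polynomial of degree $d-1$ at $0$ of
\[
\tau\mapsto\sum_{i<j_1}\sum_{k\in B_i}c_k\xi_k^\bullet e^{-k\tau},
\]
and put $P_j(t)=P(te^{-j})/\sigma_j$. For $j\in[j_1,j_2]$, the Taylor remainder coming from a block $i<j_1$ has norm at most $C_d\kappa_{i-j}R_ie^{-d(j-i)}$. Using \eqref{eq:uncovered}, and \eqref{eq:kappa} for $i>j_2$, we get $\|G_j^\bullet-P_j\|\le\eta/8$ for large $A=A(d,\ell)$.

Let $\beta_j$ be the largest modulus of a coefficient of $P_j$. Then $\|P_j\|\le C_d\beta_j$, and $\beta_{j'}\le Ce^{-0.45\gamma(j'-j)}\beta_j$ for $j'\ge j$. The ratio of two nonzero coefficients of $P_j$ changes geometrically with $j$. So, for all but $O_d(1)$ values of $j$, one monomial dominates on $U$ and $\min_U|P_j|\ge c_d\beta_j$.

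Let $j^*$ be the first $j\in[j_1,j_2]$ with $\beta_j\le c_d'\eta$, where $c_d'$ is small. If there is none, put $j^*=j_2+1$. The windows in $[j^*,j_2]$ are quiet, so all but $2\ell^2$ of them lie in clean stretches. Of the windows in $[j_1,j^*)$, all but $O_{d,\ell}(1)$ are loud. Hence $D_T'\le\mathcal N+C_{d,\ell}(1+\nu)$. Apply \eqref{eq:shadow} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Lemma \ref{lem:approx}(a)}
By Lemma \ref{lem:flt}, $Z_Q$ converges in law as $\min Q\to\infty$. Its limit $Z^\ell$ depends only on $\gamma$ and $\ell$. By \eqref{eq:R}, the limit is the same if we condition on the absence of jumps in the blocks of $Q$.

To bound $\P[Z^\ell=0]$, number the windows of $Q$ from $0$. Put $\mathsf M(u)=\int_1^uv^{(\gamma-1)/2}d\mathsf B(v)$, a Brownian motion with clock $(u^\gamma-1)/\gamma$. With $\tau=te^{-j}\le e^{-\ell}$ and $u_1=e^{j+h+1}$, the limit of $\hat G_j(t)$ is a positive multiple of
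\[
\int_1^{u_1}e^{-u\tau}d\mathsf M(u)=e^{-u_1\tau}\mathsf M(u_1)+\int_1^{u_1}\tau e^{-u\tau}\mathsf M(u)\,du.
\]
Suppose that $\mathsf M\ge-1$ on $[1,2]$ and $\mathsf M\ge1$ on $[2,e^{\ell^2}]$. Then this expression is at least $e^{-\tau}-2\tau>0$, so $Z^\ell=0$. By the reflection principle, this event has probability at least $ce^{-\gamma\ell^2/2}$. In particular, $\Lambda^\ell\ge-0.6\gamma$ for large $\ell$.

Given $\cG$, the $Z_Q$ with $Q$ clean are independent, and each has the law conditioned on the absence of jumps. Therefore
\[
\E\bigl[e^{\theta\hat S_T^\ell}\bigm|\cG\bigr]=\exp\bigl(\Lambda^\ell(\theta)(T-D_T)+o(T)\bigr),
\]
where the error has a deterministic bound. Finally, $\log\E e^{-\Lambda^\ell(\theta)D_T}=o(T)$. If $\Lambda^\ell(\theta)\le0$, this follows from Lemma \ref{lem:jumps}. Otherwise it follows from Jensen's inequality, since that lemma gives $\E D_T=o(T)$. \qed

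\subsection{Proof of Lemma \ref{lem:approx}(b)}
Call $j\in[0,T)$ \emph{regular} if $X_j^*\le\eta^{-1/4}$ and one of the following holds:
\begin{itemize}
\item[(1)] $j$ is loud;
\item[(2)] $j$ is in the core of a clean stretch $Q\subset[0,T)$, and $\hat G_j$ is $\eta$-stable.
\end{itemize}
By \eqref{eq:kappa}, for large $\ell$ we have in these two cases, respectively,
\begin{equation}\label{eq:regular}
\min_U|G_j|\ge\eta^{-1}-CX_j^*\ge1,\qquad\|G_j-\hat G_j\|\le\eta/4+C\eta^2X_j^*\le\eta/2.
\end{equation}
So a regular window contributes exactly $\min(N_j,M)$ to $\hat S_T^\ell$.

We claim that at most $4y$ windows are irregular, where $y=\ell^{-1/3}T$, outside an event of probability $e^{-\lambda T}$. Here $\ell$ and then $T$ are large. An irregular window is of one of four kinds.

First, it may lie outside the cores of the stretches in $[0,T)$. There are fewer than $y$ such windows. Second, it may be counted by $D_T'$; Lemma \ref{lem:jumps} applies to these. Third, it may have $X_j^*>\eta^{-1/4}$. By \eqref{eq:X}, there are more than $y$ such windows with probability at most $C^T\exp(-\eta^{-1/4}y/3)$.

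Fourth, it may be a core window for which the event
\[
F_j=\{\hat G_j\text{ is not $\eta$-stable and }\|\hat G_j\|\le\eta^{-1/2}\}
\]
occurs. (In a clean stretch, $\|\hat G_j\|\le CX_j^*$.) This event depends only on blocks $i\le j+h$. For $j\ge j_0(\ell)$, its probability given all blocks other than $B_j$ is at most $C\eta^{1/2}$, by Lemma \ref{lem:stable}. Passing to windows more than $h$ apart, we see that more than $y$ of these events occur with probability at most
\[
2^T(C\eta^{1/2})^{(y-j_0)/(h+1)}\le2^Te^{-c\ell^{1/6}T}.
\]
This proves the claim.

Now take $\eps$ from Corollary \ref{cor:sparse} with $\delta/2$ in place of $\delta$, and work on the good event of that corollary. If $M\eps>\delta$, fewer than $\eps T/2$ windows have $N_j>M$. For large $\ell$, these windows, the irregular ones and window $-1$ together contain at most $\delta T/2$ zeros. The irregular windows contribute at most $4My\le4\ell^{-1/12}T$ to $\hat S_T^\ell$. Hence $|S_T-\hat S_T^\ell|\le\delta T$. As $\lambda$ is arbitrary, (b) follows. \qed

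\medskip
In case (2), $G_j$ is $\eta/2$-stable and $\|G_j\|\le2\eta^{-1/2}$. So the proof also shows the following.

\begin{corollary}\label{cor:sep}
For $\delta,\lambda>0$ there is $c>0$ with the following property. For large $T$, outside an event of probability $e^{-\lambda T}$, all but $\delta T$ of the zeros counted by $S_T$ are simple and at distance at least $c$ from every other zero, in the coordinate $s=\log\frac{1+x}{1-x}$.
\end{corollary}

\section{The rate function for $\gamma=1$}
\begin{proof}[Proof of Theorem \ref{thm:explicit}]
By Theorem \ref{thm:ldp} we may work in the hyperbolic model \eqref{eq:hyp}. Fix a mesh $\Delta>0$. Let $\mathcal V_n$ be the number of sign changes in the sequence $\epsilon_k=\sgn Y(k\Delta)$, $0\le k\le n$. It is at most the number of zeros of $Y$ in $(0,n\Delta]$. By Corollary \ref{cor:sep}, for any $\delta,\lambda>0$ and small $\Delta$, the difference exceeds $\delta n\Delta$ with probability at most $e^{-\lambda n\Delta}$. With Lemma \ref{lem:exp} and the Cauchy--Schwarz inequality, this gives
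\begin{equation}\label{eq:mesh}
\Lambda_1(\theta)=\lim_{\Delta\to0}\lim_{n\to\infty}\frac1{n\Delta}\log\E e^{\theta\mathcal V_n},
\end{equation}
provided that the inner limit exists.

Let $\operatorname{Re}z>0$, so that $\tau=(1-z)/(1+z)$ has $|\tau|<1$. Put $C_k=\frac2\pi\arcsin\sech(k\Delta/2)$. Let $\mathsf A$ and $\mathsf T$ be the skew-symmetric matrices with entries $C_{l-k}$ and $\tau^{l-k}$ for $0\le k<l\le n$. Matsumoto and Shirai \cite[Section 2.4]{MS} proved that $\E\prod_{k\in S}\epsilon_k=\Pf\mathsf A_S$ for every set $S=\{k_1<k_2<\cdots\}$ of even size. Expansion along the first row gives $\Pf\mathsf T_S=\tau^{k_2-k_1}\tau^{k_4-k_3}\cdots$. Since $z^{\mathcal V_n}=\prod_{k=1}^n\frac{1+z}2(1+\tau\epsilon_{k-1}\epsilon_k)$, we obtain
\[
(\E z^{\mathcal V_n})^2=\Bigl(\frac{1+z}2\Bigr)^{2n}\Bigl(\sum_{|S|\text{ even}}\Pf\mathsf A_S\Pf\mathsf T_S\Bigr)^2=\Bigl(\frac{1+z}2\Bigr)^{2n}\det(1-\mathsf A\mathsf T).
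\]
The last step is the expansion of the Pfaffian of $\left(\begin{smallmatrix}\mathsf A&1\\-1&-\mathsf T\end{smallmatrix}\right)$.

Both matrices are Toeplitz, with symbols $\hat{\mathsf A}=2i\sum_{k\ge1}C_k\sin k\omega$ and $\hat{\mathsf T}=2i\tau\sin\omega/(1-2\tau\cos\omega+\tau^2)$. A direct computation gives
\[
\Bigl(\frac{1+z}2\Bigr)^2(1-2\tau\cos\omega+\tau^2)(1-\hat{\mathsf A}\hat{\mathsf T})=1+(z^2-1)m_\Delta(\omega),
\]
where $m_\Delta(\omega)=\cos^2\frac\omega2-\sin\omega\sum_{k\ge1}C_k\sin k\omega$. The $k$-th Fourier coefficient of $m_\Delta$ is $\frac1{4\pi}\int_{(k-1)\Delta}^{(k+1)\Delta}\sech(s/2)\,ds$. By Poisson summation,
\[
m_\Delta(\omega)=\sum_{k\in\mathbb Z}\frac{\sin\omega}{\omega+2\pi k}\sech\frac{\pi(\omega+2\pi k)}\Delta.
\]
For $0<\omega<\pi$, the terms taken in the order $k=0,-1,1,-2,\ldots$ alternate in sign and decrease in modulus. Thus $0\le m_\Delta(\omega)\le\sech(\pi\omega/\Delta)$ on $[-\pi,\pi]$, and $m_\Delta(\Delta y)\to\sech\pi y$ as $\Delta\to0$. In particular,
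\[
\psi(z)=\frac1{4\pi}\int_{-\pi}^\pi\log\bigl(1+(z^2-1)m_\Delta(\omega)\bigr)\,d\omega
\]
is analytic for $\operatorname{Re}z>0$.

The matrices $\mathsf A$ and $\mathsf T$ have bounded operator norms and differ from circulants by $O(1)$ in Hilbert--Schmidt norm. So the singular values of $1-\mathsf A\mathsf T$ are asymptotically distributed as $|1-\hat{\mathsf A}\hat{\mathsf T}|$. Bound $\log x$ above by $\log(x+\eps)$, let $\eps\to0$, and use $\int_{-\pi}^\pi\log|1-2\tau\cos\omega+\tau^2|\,d\omega=0$. This gives
\[
\limsup_{n\to\infty}u_n(z)\le0,\qquad u_n(z):=\frac1n\log|\E z^{\mathcal V_n}|-\operatorname{Re}\psi(z).
\]

The $u_n$ are subharmonic and locally uniformly bounded above, and $u_n(1)=0$. By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}, every subsequence has a further subsequence converging in $L^1_{\rm loc}$ to a subharmonic $u\le0$ with $u(1)\ge0$. By the maximum principle, $u=0$. Hence $u_n\to0$ in $L^1_{\rm loc}$. Now $|\E z^{\mathcal V_n}|\le\E|z|^{\mathcal V_n}$, and $n^{-1}\log\E e^{\theta\mathcal V_n}$ is $1$-Lipschitz in $\theta$. Averaging over small discs around $e^\theta$ gives the matching lower bound, so $n^{-1}\log\E e^{\theta\mathcal V_n}\to\psi(e^\theta)$.

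The integral formula follows from \eqref{eq:mesh} by dominated convergence. For the closed form, differentiate in $a$ to check that $\int_\R\log(1+a\sech\pi y)\,dy=\frac\pi4-\frac1\pi\arccos^2a$ for $a>-1$.
\end{proof}

\section{Variance and normal approximation}
\begin{proof}[Proof of Theorem \ref{thm:clt}]
For $1\le\ell\le j$ put $\tilde G_j=\sum_{|i-j|\le\ell}G_{j,i}$. Let $N_{j,\ell}$ be the minimum of $\ell$ and the number of zeros of $\tilde G_j$ in $(1/e,1]$. By \eqref{eq:kappa}, $\E\|\tilde G_j\|\le C$ and $\E\|G_j-\tilde G_j\|\le Ce^{-0.4\gamma\ell}$. Apply Lemma \ref{lem:stable} with $\eta=e^{-\ell\min(\gamma/5,1/3)}$, together with Markov's inequality and Lemma \ref{lem:exp}. This gives
\begin{equation}\label{eq:ned}
\P[N_j\ne N_{j,\ell}]\le Ce^{-c\ell},\qquad\E|N_j-N_{j,\ell}|^3\le Ce^{-c\ell}.
\end{equation}
The sequence $(N_{j,\ell})_j$ is $2\ell$-dependent. Hence $|\Cov(N_j,N_{j+h})|\le Ce^{-c\min(j,h)}$ for $h\geq0$. By Lemmas \ref{lem:flt} and \ref{lem:exp}, this covariance converges as $j\to\infty$ to the corresponding covariance for the zeros of $Y$.

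Take $T=\lfloor T_r\rfloor$ and $\ell=\lceil A\log T\rceil$ with $A$ large, and put $\tilde S=\sum_{\ell\le j<T}N_{j,\ell}$. By \eqref{eq:ned} and dominated convergence,
\[
\frac{\Var\tilde S}T\to v_\gamma:=\lim_{T\to\infty}\frac{\Var N^Y_T}T,
\]
where $N_T^Y$ counts the zeros of $Y$ in $[0,T]$. By \eqref{eq:ned} and Lemma \ref{lem:exp}, $N(0,r]-\tilde S$ is $O(\log T)$ in $L^2$, and also outside an event of probability $O(1/T)$.

To see that $v_\gamma>0$, note that the Kac--Rice formula gives
\[
\Cov(N_T^Y,Y(u)^2)=\mu\int_0^T\Bigl(\frac4\gamma\rho'(s-u)^2-\rho(s-u)^2\Bigr)ds.
\]
Moreover, $\int_\R(\frac4\gamma\rho'^2-\rho^2)=-\frac{\gamma+1}{2\gamma+1}\int_\R\rho^2\ne0$. So $|\Cov(N_T^Y,\int_0^TY^2)|\ge cT$ for large $T$, while $\Var\int_0^TY^2\le CT$. The Cauchy--Schwarz inequality gives $v_\gamma>0$.

Finally, consider a sum of centered $m$-dependent variables $\zeta_j$ that has variance $1$. By \cite[Theorem 2.6]{CS}, its Kolmogorov distance from $\Phi$ is at most $C(m+1)^2\sum_j\E|\zeta_j|^3$. For the standardized $\tilde S$ this is $O(\ell^2/\sqrt T)$. Replacing $\tilde S$ by $N(0,r]$ adds $O(\log T/\sqrt T)$.
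\end{proof}

\section{Random polynomials}
\begin{lemma}\label{lem:end}
For $\delta,\lambda>0$ there is $a>0$ such that, for large $n$,
\[
\P\bigl[N_{f_n}[e^{-a(\log n)/n},1]\ge\delta\log n\bigr]\le n^{-\lambda}.
\]
\end{lemma}
\begin{proof}
Put $T=\log n$ and $g(\tau)=f_n(e^{-\tau/n})$. By Markov's inequality there is $B$ such that $|g|\le n^B$ on the disc $|\tau|\le T$, outside an event of probability $n^{-\lambda-1}$. Suppose also that $g$ has at least $\delta T$ zeros in $[0,aT]$. Dividing by Blaschke factors, we get, for small $a<1$,
\begin{equation}\label{eq:small}
\sup_{[0,aT]}|g|\le n^Ba^{\delta T}\le n^{-2}.
\end{equation}

Let $m=\lceil\lambda'T\rceil$, $w=\lfloor n/(2m)\rfloor$ and $k_l=\lceil n/2\rceil+lw$ for $0\le l<m$. Generate each $\xi_{k_l}$ from two copies and a fair coin. Call $l$ active if the difference of the copies has modulus in $[1/H,H]$. For suitable $H$, this has probability $p_0>0$.

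Two distinct choices of the active coins give functions differing by $c_ne^{-k_l\tau/n}\Pi(e^{-w\tau/n})$ for some $l$. Here $\Pi$ is a polynomial with coefficients bounded by $C$ and $|\Pi(0)|\ge1/C$. As $\tau$ ranges over $[0,aT]$, its argument covers $[e^{-a/(3\lambda')},1]$. By Montel's theorem, the supremum of $|\Pi|$ on this interval is bounded below, uniformly in $n$. The difference thus exceeds $c|c_n|n^{-a}>2n^{-2}$ somewhere on $[0,aT]$.

So at most one choice satisfies \eqref{eq:small}, and that event has probability at most $(1-p_0/2)^m$. Take $\lambda'$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Fix $\delta\in(0,1)$ and $\lambda>0$, and take $a$ from Lemma \ref{lem:end}. The interval in that lemma and the windows with $ae^j\log n\le n$ cover $(0,1]$.

Put $T=\lfloor\log n-3\log\log n\rfloor$. For $0\le j<T$, replacing $f$ by $f_n$ changes $G_j$ in norm by at most
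\[
C\sum_{k>n}|c_k\xi_k|\exp\Bigl(-\frac{k\log^3n}{4n}\Bigr).
\]
This has mean at most $e^{-\log^2n}$ for large $n$. For fixed $\ell$, it is therefore at most $\eta/2$ outside an event of probability $n^{-\lambda}$. By \eqref{eq:regular}, $f$ and $f_n$ then have the same number of zeros in every regular window.

For large $\ell$, Section \ref{sec:approx} shows that at most $4\ell^{-1/3}T$ windows are irregular, outside an event of probability $e^{-\lambda T}$. Only $O(\log\log n)$ further windows remain. Apply Corollary \ref{cor:sparse} to both $f$ and $f_n$, and use Lemma \ref{lem:end}. For large $n$ we obtain
\[
\P\bigl[|N_{f_n}(0,1]-S_T|>3\delta\log n\bigr]\le Ce^{-\lambda T}.
\]
Since $T\sim\log n$, the variables $N_{f_n}(0,1]/\log n$ and $S_T/T$ are exponentially equivalent. They therefore satisfy the same LDP \cite[Theorem 4.2.13]{DZ}.
\end{proof}

\end{document}
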